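# The Davis theorem for noncommutative martingales

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Pisier–Xu $H_1$-norm of a noncommutative martingale is equivalent to the integral of the distribution function of its maximal function, defined through projections. In particular $H_1^{\max}\subset H_1$, which solves a problem of Junge and Xu. We also obtain the $K$-functional of $(H_1,L_\infty)$, the Burkholder–Davis–Gundy inequality for convex moderate functions, a version for $p<1$ on regular filtrations, and the Fefferman–Stein maximal characterization of Mei's operator-valued Hardy space. The main tool is a determinant argument showing that Cuculescu's projections are nearly optimal for arbitrary sequences of self-adjoint operators.

## 1. Introduction

Let $(\mathcal M,\tau)$ be a semifinite von Neumann algebra. Let $(\mathcal M_n)_{n\ge1}$ be a filtration with weak\* dense union and trace-preserving conditional expectations $E_n$, and put $E_0=E_1$. For a martingale $x=(x_n)$ with $x_0=0$ and differences $dx_n$, set
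$$S_c(x)=\Big(\sum_n|dx_n|^2\Big)^{1/2},\qquad s_c(x)=\Big(\sum_nE_{n-1}|dx_n|^2\Big)^{1/2},$$
and $S_r(x)=S_c(x^*)$, $s_r(x)=s_c(x^*)$. The Hardy space $H_1$ of Pisier and Xu [PX] has the norm
$$\|x\|_{H_1}=\inf\{\|S_c(y)\|_1+\|S_r(z)\|_1:\ x=y+z,\ \ y,z\text{ martingales}\}.$$
In the commutative case, Davis' theorem [D] says that $\|x\|_{H_1}\approx\|\sup_n|x_n|\|_1$.

### Previous results

For $0<\theta<1$, the quasi-norm of $(x_n)$ in $L_1(\ell_\infty^\theta)$ is the infimum of $\|a\|_{1/(1-\theta)}\|b\|_{1/\theta}$ over factorizations $x_n=av_nb$ with contractions $v_n$. The space $H_1^{\max}$ consists of the martingales in $L_1(\ell_\infty^{1/2})$.

- For $1<p<\infty$, the maximal and square function norms are equivalent, by Pisier–Xu [PX] and Junge [J].
- Junge and Xu [JX1, §4] showed that $H_1\not\subset H_1^{\max}$. They posed the inclusion $H_1^{\max}\subset H_1$ as a problem, calling it "entirely open".
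- Junge–Mei [JM] and Perrin [Pe] proved Davis decompositions that start from the square function. Randrianantoanina [R2] extended these to symmetric spaces and computed $K$-functionals of Hardy spaces in terms of square functions.
- Hong, Junge and Parcet [HJP] proved that $H_1\subset L_1(\ell_\infty^\theta)+L_1(\ell_\infty^{1-\theta})$ for $\theta\ne\frac12$.

None of these results bounds the $H_1$-norm by a maximal norm. To my knowledge the Junge–Xu problem has remained open.

### New results

For a family $x=(x_i)$ of measurable operators, put
$$m_x(\lambda)=\inf\{\tau(1-e):\ e\in\mathcal M\text{ a projection},\ \sup_i\|ex_ie\|_\infty\le\lambda\},$$
$$\mu_x^*(s)=\inf\{\lambda:m_x(\lambda)\le s\},\qquad \|x\|_{\Lambda_p}=\|\mu^*_x\|_{L_p(0,\infty)}.$$
For a sequence of functions, $m_x$ and $\mu_x^*$ are the distribution function and the decreasing rearrangement of $\sup_i|x_i|$. The quantity $m_x$ is the one estimated in Cuculescu's weak type inequality [Cu]. Quasi-norms of this kind were studied by Cadilhac and Ricard [CR].

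**Theorem A.** *For every $L_1$-martingale $x$, with universal constants,*
$$\|x\|_{H_1}\approx\|x\|_{\Lambda_1}=\int_0^\infty m_x(\lambda)\,d\lambda .$$
*In particular $H_1^{\max}\subset H_1$, and the converse of the Hong–Junge–Parcet inequality holds.*

Call a martingale *simple* if it is finite and lies in $f\mathcal Mf$ for a projection $f\in\mathcal M_1$ of finite trace. Call the filtration *$R$-regular* if $a\le RE_{n-1}a$ for all $n$ and all $0\le a\in\mathcal M_n$.

**Theorem B.** *Let $0<p<2$ and let the filtration be $R$-regular. For simple $x$,*
$$\|x\|_{\Lambda_p}\approx_{p,R}\inf\{\|s_c(y)\|_p+\|s_r(z)\|_p:\ x=y+z,\ \ y,z\text{ simple}\}.$$

Let $(u_n)$ be free Haar unitaries. For a finite martingale put $S(x)=|\sum_nu_n\otimes dx_n|$. This single operator encodes the mixed row and column square function norms; see (T5) below. We identify $x\in L_1+\mathcal M$ with the martingale $(E_nx)$.

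**Theorem C.** (i) *For $1<q\le\infty$, $x\in L_1(\mathcal M)+L_q(\mathcal M)$ and $t>0$,*
$$K(t,x;H_1,L_q)\approx_qK(t,\mu_x^*;L_1,L_q).$$
*In particular $K(t,x;H_1,\mathcal M)\approx\int_0^t\mu_x^*(s)\,ds$.*

(ii) *Let $\Phi$ be a convex Orlicz function such that $\Phi(t^{1/q})$ is concave for some $q<\infty$. For finite martingales in $L_1+L_q$,*
$$\int_0^\infty\Phi(\mu_x^*(s))\,ds\approx_q\tau\,\Phi(S(x)).$$
*Moreover $\|x\|_{H_1}\approx\mathbb E\|\sum_n\varepsilon_ndx_n\|_1$, where the $\varepsilon_n$ are independent random signs.*

Finally, let $H_1(\mathbb R^d,\mathcal M)$ be Mei's Hardy space [M], defined by column and row Lusin area functions. Let $P_t$ be the Poisson kernel.

**Theorem D.** *For $f\in L_1(\mathbb R^d;L_1(\mathcal M))$,*
$$\|f\|_{H_1(\mathbb R^d,\mathcal M)}\approx_d\|(P_t*f)_{t>0}\|_{\Lambda_1}.$$
*In particular, $f\in H_1(\mathbb R^d,\mathcal M)$ if and only if the right side is finite.*

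The obstacle in Theorem A is that the projections defining $m_x$ are not adapted, and there is no running maximum to replace them. Section 3 overcomes this: the greedy construction of Cuculescu, which is adapted, loses only a constant factor after integration in $\lambda$.

## 2. Preliminaries

Write $\chi_\lambda(a)=\chi_{(\lambda,\infty)}(|a|)$, and let $\mu(a)$ be the singular value function of $a$. The *rank* of $a$ is the trace of its support. We use three elementary facts.

**(P1)** Suppose $x=\sum_kx^{(k)}$, where the sum is finite or converges in $L_1$ in each coordinate. Intersecting projections gives $m_x(\sum\lambda_k)\le\sum m_{x^{(k)}}(\lambda_k)$. Hence
$$\mu^*_{x+y}(2s)\le\mu_x^*(s)+\mu_y^*(s),\qquad \|x\|_{\Lambda_1}^{1/2}\le\sum_k\|x^{(k)}\|_{\Lambda_1}^{1/2}.$$
For the second inequality, take $\lambda_k$ proportional to $\|x^{(k)}\|_{\Lambda_1}^{1/2}$.

**(P2)** We have $\tau(\chi_\lambda(x_i))\le2m_x(\lambda)$, because $x_i-ex_ie$ has rank at most $2\tau(1-e)$. Taking real or imaginary parts does not increase $m_x$. If the family lies in a corner $f\mathcal Mf$, then $m_x$ can be computed there, by replacing $e$ with $e\wedge f$.

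**(P3)** If $\pm x_i\le G$ for all $i$, then $\mu_x^*\le\mu(G)$. If $x_i=av_ib$ with contractions $v_i$ and $1/p=1/r+1/s$, where $r,s<\infty$, then
$$\|x\|_{\Lambda_p}\le2^{1/p}\|a\|_r\|b\|_s.$$
To see this, normalize both norms to be $1$ and use $e=\chi_{[0,\lambda^{p/r}]}(|a^*|)\wedge\chi_{[0,\lambda^{p/s}]}(|b|)$. In particular, if $\pm y_i\le G$, then $y_i=G^{1/2}v_iG^{1/2}$, and so
$$\|(y_iC)_i\|_{\Lambda_p}\le2^{1/p}\|G\|_2\|C\|_r,\qquad 1/p=1/2+1/r.\tag{2.1}$$

We also use the following published results.

**(T1)** [J] If $1<q\le\infty$ and $0\le a\in L_q$, there is $G$ with $E_na\le G$ for all $n$ and $\|G\|_q\lesssim_q\|a\|_q$. Thus $\|(E_nx)\|_{\Lambda_q}\lesssim_q\|x\|_q$.

**(T2)** [PX] $H_1$ embeds continuously in $L_1$, and finite martingales are dense in it. For $2\le q<\infty$, $\|x\|_q\approx_q\max(\|S_c(x)\|_q,\|S_r(x)\|_q)$.

**(T3)** [JM, Pe]; see also [R2, Appendix]. We have $H_1=h_1^d+h_1^c+h_1^r$ with equivalent norms. The summands are the completions of the simple martingales for the norms $\sum\|dx_n\|_1$, $\|s_c(x)\|_1$ and $\|s_r(x)\|_1$.

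**(T4)** [PR, Theorem 2.1] For $w\in L_1$ and $\lambda>0$, there is a decomposition into martingales $w=\alpha+\beta+\rho$ with
$$\|\alpha\|_1+\sum_n\|d\beta_n\|_1\lesssim\|w\|_1,\qquad\|\alpha\|_\infty\lesssim\lambda.$$
Moreover there is a projection $e$ with $\tau(1-e)\lesssim\|w\|_1/\lambda$ and $e\rho_ne=0$ for all $n$.

**(T5)** [LPP, HP] For $r=1$ or $2\le r<\infty$, both $\|\sum u_n\otimes a_n\|_r$ and $\|\sum\varepsilon_n\otimes a_n\|_r$ are equivalent to the mixed norm of $(a_n)$. This is the norm of the sum of the column and row spaces if $r=1$, and of their intersection if $r\ge2$. The natural projection onto the elements $\sum u_n\otimes a_n$ is bounded on $L_r$.

## 3. Cuculescu's construction is nearly optimal

For a family $y$, put
$$\Gamma_y(\lambda)=\sum_{l\ge0}(l+1)\,m_y(2^{l-3}\lambda).$$
This function is decreasing. A change of variables gives, for $0<p<\infty$,
$$\int_0^\infty\Gamma_y(\lambda)\,d\lambda=32\|y\|_{\Lambda_1},\qquad\sum_{j\in\mathbb Z}4^{jp}\,\Gamma_y(4^j)\lesssim_p\|y\|^p_{\Lambda_p}.\tag{3.1}$$

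**Theorem 3.1.** *Let $\lambda>0$. Let $x_n,y_n\in L_1(\mathcal M)$, $1\le n\le N$, be self-adjoint, and let $q_1\ge\dots\ge q_N$ be projections. Put $p_n=\chi_\lambda(q_nx_nq_n)$. Assume that*
$$q_{n+1}p_n=0\quad(n<N),\qquad\|q_n(x_n-y_n)q_n\|_\infty\le\lambda/4\quad(n\le N).$$
*Then $\sum_n\tau(p_n)\le30\,\Gamma_y(\lambda)$.*

No filtration is involved. Until Section 8 we use only the case $y=x$. Cuculescu's construction is the case $q_1=1$, $q_{n+1}=q_n-p_n$.

*Proof.* Assume $\Gamma:=\Gamma_y(\lambda)<\infty$.

**Step 1: a majorant with small determinant.** Choose projections $e_l$, $l\ge0$, with
$$\sup_n\|e_ly_ne_l\|_\infty\le2^{l-3}\lambda,\qquad\tau(1-e_l)\le2m_y(2^{l-3}\lambda).$$
If the last quantity is zero, $e_l=1$ works by (P2). The projections $f_k=\bigwedge_{l\ge k}e_l$ increase, and $\sum_{k\ge0}\tau(1-f_k)\le2\Gamma$.

Put $g_0=f_0$ and $g_k=f_k-f_{k-1}$. Fix $K$ and let $a=\sum_{k\le K}8^kg_k\in f_K\mathcal Mf_K$. We have $\|g_ky_ng_l\|_\infty\le2^{\max(k,l)-3}\lambda$. So for a vector $\xi=f_K\xi$, Cauchy–Schwarz gives
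$$|\langle f_Ky_nf_K\xi,\xi\rangle|\le\frac\lambda8\Big(\sum_k2^k\|g_k\xi\|\Big)^2\le\frac\lambda4\langle a\xi,\xi\rangle .$$
Logarithms and inverses will be taken in the relevant corners. We have shown that
$$\pm f_Ky_nf_K\le\frac\lambda4a,\qquad\tau(\log a)=\log8\sum_{k\le K}k\,\tau(g_k)\le2\,\Gamma\log8 .\tag{3.2}$$

**Step 2: compressions of the majorant.** Put
$$p_n^+=\chi_{(\lambda,\infty)}(q_nx_nq_n),\qquad\pi_n=p_n^+\wedge f_K,\qquad r_n=\sum_{k\ge n}\pi_k .$$
The $\pi_n$ are mutually orthogonal and have finite trace. Also $r_{n+1}\le q_n-p_n$. The orthogonal projections $p_n^+$ and $q_n-p_n$ commute with $q_nx_nq_n$, so
$$r_nx_nr_n=\pi_nx_n\pi_n+r_{n+1}x_nr_{n+1}\ge\lambda\pi_n-\lambda r_{n+1}.$$
By (3.2) and the hypothesis on $x_n-y_n$, it follows that $r_nar_n\ge3\pi_n-5r_{n+1}$. Thus $b_n=\frac16r_n(a+5)r_n$ satisfies
$$r_n\le b_n\le r_nar_n,\qquad b_n\ge\tfrac43\pi_n,\qquad r_{n+1}b_nr_{n+1}=b_{n+1}.$$

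**Step 3: Schur complements.** In the finite algebra $r_n\mathcal Mr_n$, let
$$T=r_n-b_{n+1}^{-1}r_{n+1}b_n\pi_n .$$
Then $T^*b_nT=b_{n+1}+\sigma_n$, where $\sigma_n\in\pi_n\mathcal M\pi_n$ is the Schur complement. Since $\pi_nT=\pi_n$, the inequality $b_n\ge\frac43\pi_n$ gives $\sigma_n\ge\frac43\pi_n$.

The Fuglede–Kadison determinant $\det v=\exp\tau(\log|v|)$ is multiplicative on invertible elements [FK]. The unitary $r_{n+1}-\pi_n$ conjugates $T$ to $T^{-1}$, so $\det T=1$. Therefore
$$\tau(\log b_n)=\tau(\log b_{n+1})+\tau(\log\sigma_n)\ge\tau(\log b_{n+1})+\tau(\pi_n)\log\tfrac43 .$$
Summing over $n$, we get
$$\log\tfrac43\sum_n\tau(\pi_n)\le\tau(\log b_1)\le\tau(\log(r_1ar_1))\le\tau(\log a).$$
The last inequality holds because $\mu(r_1(a-f_K)r_1)\le\mu(a-f_K)$.

Finally, $\tau(p_n^+)\le\tau(\pi_n)+\tau(1-f_K)$. Let $K\to\infty$, and repeat the argument with $-x_n,-y_n$. The result follows from (3.2), since $4\log8/\log\frac43<30$. ∎

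## 4. A Davis decomposition from the maximal function

In this section and the next, $\tau(1)=1$, all operators are bounded, and $1\le n\le N$.

**Proposition 4.1.** *Let $d_n\in\mathcal M_n$ be self-adjoint. There are self-adjoint $v_n\in\mathcal M_n$ and projections $P_n^j\in\mathcal M_n$, $j\ge0$, with $P_0^j=1$, such that*
$$\|P^j_{n-1}(d_n-v_n)P^j_{n-1}\|_\infty\le3\cdot4^j,$$
$$\sum_n\|v_n\|_1+\sum_{j\ge0}4^j\tau(1-P_N^j)\lesssim\|(d_n)\|_{\Lambda_1}.$$
*The $P_n^j$ decrease in $n$ and equal $1$ for large $j$.*

*Proof.* Define inductively in $n$
$$p_n^j=\chi_{4^j}(P^j_{n-1}d_nP^j_{n-1}),\qquad P_n^j=1-\bigvee_{l\le n,\ k\ge j}p_l^k .$$
These projections decrease in $n$ and increase in $j$. Choose $J$ with $4^J\ge\max_n\|d_n\|_\infty$. Then $P_n^j=1$ for $j\ge J$.

Theorem 3.1 applies for each $j$, with $q_n=P^j_{n-1}$. By (3.1),
$$\sum_j4^j\tau(1-P_N^j)\le\frac43\sum_{j,n}4^j\tau(p_n^j)\lesssim\|(d_n)\|_{\Lambda_1}.\tag{4.1}$$

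Fix $n$ and write $P^j=P^j_{n-1}$. Put $w_j=0$ for $j\ge J$. By downward induction on $j\geq 0$, define
$$t_j=P^j\Big(d_n-\sum_{k>j}w_k\Big)P^j,\qquad w_j=t_j\,\chi_{4^j}(t_j).$$
Then $\|t_j-w_j\|_\infty\le4^j$. Since $t_j=P^j(t_{j+1}-w_{j+1})P^j$, we also have $\|w_j\|_\infty\le4^{j+1}$.

Set $v_n=\sum_jw_j$. As $w_k=P^kw_kP^k$,
$$P^j(d_n-v_n)P^j=t_j-w_j-\sum_{k<j}w_k,$$
and this has norm at most $3\cdot4^j$.

Let $\rho_j$ be the rank of $w_j$. The operator $t_j$ differs from $P^jd_nP^j$ by an operator of rank at most $\sum_{k>j}\rho_k$. Hence $\rho_j\le\tau(p_n^j)+\sum_{k>j}\rho_k$, and
$$\sum_j4^j\rho_j\le\sum_j4^j\tau(p_n^j)+\frac13\sum_k4^k\rho_k .$$
It follows that $\|v_n\|_1\le\sum_j4^{j+1}\rho_j\le6\sum_j4^j\tau(p_n^j)$. Sum over $n$ and use (4.1). ∎

## 5. Martingales with predictably bounded jumps

We now stop a second time, as in [PR] and [R2]. We then apply the triangular splitting of [R1].

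**Proposition 5.1.** *Let $0<p<2$, and let $z$ be a self-adjoint martingale with $z_1=0$. For $j\ge0$, let $P_n^j\in\mathcal M_n$ be projections that decrease in $n$ and equal $1$ for large $j$. Assume that $\|P^j_{n-1}dz_nP^j_{n-1}\|_\infty\le6\cdot4^j$ for $n\ge2$. Put*
$$B=1+\|z\|_{\Lambda_p}^p+\sum_{j\ge0}4^{jp}\tau(1-P_N^j).$$
*Then $z=z^c+z^r$, where $z^c,z^r$ are bounded martingales with $\|s_c(z^c)\|_p^p+\|s_r(z^r)\|_p^p\lesssim_pB$.*

*Proof.* Fix $j$ and put $\lambda=4^j$. Define $q_n=q_n^j\in\mathcal M_n$ by $q_0=1$ and
$$\pi_n=\chi_\lambda(q_{n-1}z_nq_{n-1}),\qquad q_n=(q_{n-1}-\pi_n)\wedge P_n^j .$$
Then $1-q_N=(1-P_N^j)\vee\bigvee_n\pi_n$. Theorem 3.1 and (3.1) give
$$\sum_j4^{jp}\tau(1-q_N^j)\lesssim_pB.\tag{5.1}$$

We have $\|q_nz_nq_n\|_\infty\le\lambda$, and hence $\|q_{n-1}z_nq_{n-1}\|_\infty\le7\lambda$. Therefore
$$\|q_{n-1}z_nq_{n-1}\|_2^2-\|q_nz_nq_n\|_2^2\le2(7\lambda)^2\tau(q_{n-1}-q_n).$$
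By martingale orthogonality,
$$\|q_{n-1}dz_nq_{n-1}\|_2^2=\|q_{n-1}z_nq_{n-1}\|_2^2-\|q_{n-1}z_{n-1}q_{n-1}\|_2^2 .$$
Sum over $n$ and use $\mu(q_Nz_Nq_N)\le\min(\mu(z_N),\lambda)$. This gives
$$\mathcal E_j:=\sum_n\|q^j_{n-1}dz_nq^j_{n-1}\|_2^2\le\tau\big(\min(|z_N|,4^j)^2\big)+98\cdot4^{2j}\tau(1-q_N^j).$$
For $t\ge0$ we have $\sum_j4^{j(p-2)}\min(t,4^j)^2\lesssim_pt^p$. So (P2) and (5.1) yield
$$\sum_j4^{j(p-2)}\mathcal E_j\lesssim_pB.\tag{5.2}$$

Put $Q_n^j=\bigwedge_{k\ge j}q_n^k$, $Q_n^{-1}=0$ and $\Delta_n^j=Q_n^j-Q_n^{j-1}$. Since $Q_n^j=1$ for large $j$, the $\Delta_n^j$ form a finite partition of $1$. Define
$$dz_n^c=\sum_jQ^j_{n-1}\,dz_n\,\Delta^j_{n-1},\qquad dz_n^r=\sum_j\Delta^j_{n-1}\,dz_n\,Q^{j-1}_{n-1}.$$
These are martingale differences with sum $dz_n$.

Let $w_n=\sum_j4^j\Delta_n^j\in\mathcal M_n$. By (5.1), $\tau(w_N^p)\lesssim_pB$. The operators
$$w_n^{p-2}=\sum_{j\ge0}\big(4^{j(p-2)}-4^{(j+1)(p-2)}\big)Q_n^j$$
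decrease in $n$. Hence, by (5.2),
$$\tau\big(s_c(z^c)^2w_N^{p-2}\big)\le\sum_n\tau\big(|dz_n^c|^2w_{n-1}^{p-2}\big)=\sum_{n,j}4^{j(p-2)}\|Q^j_{n-1}dz_n\Delta^j_{n-1}\|_2^2\lesssim_pB .$$
Hölder's inequality now gives
$$\|s_c(z^c)\|_p\le\tau\big(s_c(z^c)^2w_N^{p-2}\big)^{1/2}\,\tau(w_N^p)^{1/p-1/2}\lesssim_pB^{1/p}.$$
The same computation applies to $(z^r)^*$. ∎

## 6. Proofs of Theorems A and B

### The upper bound for the maximal function

This direction uses a known factorization [HJP, CRX]. We include the proof because Section 8 needs it.

**Lemma 6.1.** *Let $0<p<2$ and $1/r=1/p-1/2$. Let $x\neq0$ be simple of length $N$. There are $A_l\in\mathcal M_N$ and $C_l\in\mathcal M_{l-1}$, $1\le l\le N$, where $\mathcal M_0=\mathcal M_1$, such that*
$$x_n=\sum_lE_n(A_l)C_l,\qquad\Big(\sum_l\|A_l\|_2^2\Big)^{1/2}\Big\|\Big(\sum_l|C_l|^2\Big)^{1/2}\Big\|_r\lesssim_p\|s_c(x)\|_p .$$
*If $x_1=0$, then $E_{l-1}A_l=0$. Moreover $\|x\|_{\Lambda_p}\lesssim_p\|s_c(x)\|_p$.*

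*Proof.* Work in a finite corner containing $x$. For small $\epsilon>0$ put $s_0=0$ and $s_k^2=\epsilon+\sum_{i\le k}E_{i-1}|dx_i|^2$. The sequence $s_k^{2-p}$ increases, by operator monotonicity. Set
$$C_l=(s_l^{2-p}-s_{l-1}^{2-p})^{1/2},\qquad A_l=\sum_{k\ge l}dx_k\,s_k^{p-2}C_l .$$
The asserted identities follow at once, and $\sum_lC_l^2=s_N^{2-p}$. By orthogonality and the concavity of $a\mapsto\tau(a^{p/2})$,
$$\sum_l\|A_l\|_2^2=\sum_k\tau(|dx_k|^2s_k^{p-2})\le\sum_k\tau\big((s_k^2-s_{k-1}^2)s_k^{p-2}\big)\le\frac2p\tau(s_N^p).$$
This proves the norm estimate.

Now let $A=\sum A_l\otimes e_{1l}$ and $C=\sum C_l\otimes e_{l1}$. Then $x_n\otimes e_{11}=(E_n\otimes\mathrm{id})(A)\,C$. Apply (T1) to $|\operatorname{Re}A|$ and $|\operatorname{Im}A|$, and then use (2.1). ∎

### Proof of Theorem A

Since $\pm\operatorname{Re}x_n\le\sum_k|\operatorname{Re}dx_k|$, and likewise for imaginary parts,
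$$\|x\|_{\Lambda_1}\lesssim\sum_k\|dx_k\|_1.\tag{6.1}$$
Lemma 6.1 and (P1) bound the $\Lambda_1$ quasi-norm on $h_1^c$, and on $h_1^r$ by taking adjoints. By (T3), $\|x\|_{\Lambda_1}\lesssim\|x\|_{H_1}$.

For the converse, first let $x$ be simple. By (P2) and scaling, we may assume that $x$ is self-adjoint and that $\tau(1)=\|x\|_{\Lambda_1}=1$. Then $\|(dx_n)\|_{\Lambda_1}\le2$. Apply Proposition 4.1 to $d_n=dx_n$, and put
$$dy_1=dx_1,\qquad dy_n=v_n-E_{n-1}v_n\quad(n\ge2),\qquad z=x-y .$$
Then $\|y\|_{H_1}\le\sum\|dy_n\|_1\lesssim1$. By (6.1), $\|z\|_{\Lambda_1}\lesssim1$. For $n\ge2$,
$$dz_n=(dx_n-v_n)-E_{n-1}(dx_n-v_n).$$
Since $P^j_{n-1}\in\mathcal M_{n-1}$, this gives $\|P^j_{n-1}dz_nP^j_{n-1}\|_\infty\le6\cdot4^j$. Proposition 5.1 with $p=1$ and (T3) give $\|z\|_{H_1}\lesssim1$. Hence $\|x\|_{H_1}\lesssim1$.

On martingales of a fixed length $N$, both quantities are bounded by $C_N\|x_N\|_1$. So the inequality extends by approximation to all finite $L_1$-martingales.

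Finally let $\|x\|_{\Lambda_1}<\infty$, and let $x^N$ be $x$ stopped at time $N$. For positive $a_k$, the reverse Minkowski inequality reads $\sum\|a_k\|_{1/2}\le\|\sum a_k\|_{1/2}$. Apply it to blocks of the squared column and row square functions. For $N_0<\dots<N_L$ this gives
$$\sum_k\|x^{N_k}-x^{N_{k-1}}\|_{H_1}^2\le\|x^{N_L}\|^2_{H_1}\lesssim\|x\|_{\Lambda_1}^2 .$$
Thus $(x^N)$ is Cauchy in $H_1$, and $\|x\|_{H_1}\lesssim\|x\|_{\Lambda_1}$.

The last sentence of the theorem follows from (P1) and (P3). ∎

### Proof of Theorem B

The inequality $\lesssim$ is Lemma 6.1. For the converse, normalize as above with $\|x\|_{\Lambda_p}=1$. By (P2) the constant martingale $x_1$ satisfies the required bound, so it suffices to treat $z=(x_n-x_1)$.

Let $\pi\in\mathcal M_{n+1}$ be a projection. Put $h=E_n\pi$ and let $\hat\pi\in\mathcal M_n$ be the support of $h$. From $\pi\le Rh$ we get $\pi\le\hat\pi$ and $\pi(h+\epsilon)^{-1}\pi\le R\pi$. Thus
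$$\tau(\hat\pi)=\lim_{\epsilon\to0}\tau\big(h(h+\epsilon)^{-1}\big)=\lim_{\epsilon\to0}\tau\big(\pi(h+\epsilon)^{-1}\big)\le R\,\tau(\pi).$$

Now set $P_0^j=1$ and
$$\pi_n^j=\chi_{4^j}(P^j_{n-1}dz_{n+1}P^j_{n-1}),\qquad P_n^j=P^j_{n-1}-\hat\pi_n^j\in\mathcal M_n .$$
Here $\hat\pi_n^j\le P^j_{n-1}$, because $E_n\pi_n^j\le P^j_{n-1}$. Then $\|P_n^jdz_{n+1}P_n^j\|_\infty\le4^j$. Theorem 3.1 gives $\tau(1-P_N^j)\le30R\,\Gamma_{dz}(4^j)$. Apply (3.1) and Proposition 5.1. ∎

## 7. Proof of Theorem C

We use the standard fact that an operator $a$ and the function $\mu(a)$ have the same $K$-functional for $(L_1,L_q)$.

**(i)** The inequality $\gtrsim$ follows from (P1), Theorem A and (T1).

For the converse, let $x\neq0$ and suppose $K=K(t,\mu_x^*;L_1,L_q)$ is finite. Since $x$ is a weak limit of $(E_nx)$, the argument for (P2) gives $\mu_{2s}(x)\le\mu_x^*(s)$. So we can write $x=w+z$ with $\|w\|_1+t\|z\|_q\lesssim K$.

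Put $T=t^{q'}$, where $q'$ is the conjugate exponent. Apply (T4) to $w$ with $\lambda=K/T$. Then $\|\alpha\|_q\le\|\alpha\|_1^{1/q}\|\alpha\|_\infty^{1/q'}\lesssim K/t$. Also $\mu_\rho^*$ vanishes beyond a constant multiple of $T$. As $\rho=x-\beta-(z+\alpha)$, (P1) gives
$$\|\rho\|_{\Lambda_1}\lesssim\int_0^T\mu^*_\rho\lesssim\int_0^T\big(\mu^*_x+\mu^*_\beta+\mu^*_{z+\alpha}\big)\lesssim_qK .$$
The last step uses Hölder's inequality, (6.1) and (T1). By Theorem A,
$$\|\beta+\rho\|_{H_1}+t\|z+\alpha\|_q\lesssim_qK.$$

**(ii)** We may assume $2\le q<\infty$. By [R2, Proposition A.1], if $K(t,f;L_1,L_q)\le K(t,g;L_1,L_q)$ for all $t$, then $\int\Phi(f)\lesssim_q\int\Phi(g)$. In view of (i), it therefore suffices to prove
$$K(t,x;H_1,L_q)\approx_qK(t,S(x);L_1,L_q).\tag{7.1}$$
By (T2) and (T5), the map $x\mapsto\sum u_n\otimes dx_n$ is bounded from $H_1$ to $L_1$ and from $L_q$ to $L_q$. This gives $\gtrsim$.

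For the converse, let $N$ be the length of $x$. For $F$ in the tensor product of the free group algebra with $\mathcal M$, let $a_k(F)$ be the coefficient of $u_k$. Put
$$\mathcal RF=\Big(\sum_{k\le n}\varepsilon_k\,a_k(F)\Big)_{n\le N}.$$
This is a martingale for the filtration $L_\infty(\varepsilon_1,\dots,\varepsilon_n)\otimes\mathcal M$. By (T5), Theorem A and (T1), $\|\mathcal RF\|_{\Lambda_r}\lesssim_q\|F\|_r$ for $r=1,q$. Hence $\tilde x=(\sum_{k\le n}\varepsilon_kdx_k)_n$ satisfies
$$K(t,\mu^*_{\tilde x};L_1,L_q)\lesssim_qK(t,S(x);L_1,L_q).$$

The sequence $\tilde x$ is also a martingale for the filtration $L_\infty(\varepsilon_1,\dots,\varepsilon_N)\otimes\mathcal M_n$, and $\mu^*_{\tilde x}$ does not depend on the filtration. Apply (i) to this second filtration. The map $y\mapsto\sum_{n\le N}\mathbb E(\varepsilon_ndy_n)$ is bounded on the corresponding spaces $H_1$ and $L_q$, and it sends $\tilde x$ to $x$. This proves (7.1).

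The last assertion follows by taking $\Phi(t)=t$ and using Theorem A and (T5). ∎

## 8. Proof of Theorem D

Constants in this section may depend on $d$. Write $H_1(\mathbb R^d)$ for $H_1(\mathbb R^d,\mathcal M)$. For $z=(y,t)\in\mathbb R^{d+1}_+$, write $P_z=P_t(\cdot-y)$.

Let $\mathsf H^1$ be the classical Hardy space of scalar or $L_2(\mathcal M)$-valued functions. Its atoms are the functions $b$ supported in a ball $B$ with $\int b=0$ and $\|b\|_2\le|B|^{-1/2}$. We use the standard Hilbert-valued theory of $\mathsf H^1$ (see [St]), including the molecule estimate
$$\int g=0\quad\Longrightarrow\quad\|g\|_{\mathsf H^1}^2\lesssim\int\frac{\|g(y)\|^2}{P_z(y)}\,dy.\tag{8.1}$$

By Mei's atomic decomposition [M, XXX], $H_1(\mathbb R^d)$ is the space of $\ell_1$-combinations of column atoms and their adjoints, with an equivalent norm. A column atom is a product $bh$, where $b$ is an $\mathsf H^1$-atom and $h$ is in the unit ball of $L_2(\mathcal M)$. Mei normalizes an atom $a$ by $\tau(\sigma)\le|B|^{-1/2}$, where $\sigma=(\int|a|^2)^{1/2}$. This is the same condition: take $h=(\sigma/\tau(\sigma))^{1/2}$. Consequently
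$$\|gh\|_{H_1(\mathbb R^d)}\lesssim\|g\|_{\mathsf H^1}\|h\|_2,\qquad\|ka\|_{H_1(\mathbb R^d)}\lesssim\|k\|_{\mathsf H^1}\|a\|_1\tag{8.2}$$
for scalar $k$ and $a\in L_1(\mathcal M)$.

We also use the fact that (T1) holds for the Poisson semigroup in place of $(E_n)$ [M, JX2].

### Step 1: the grand maximal function

Let $\mathcal A$ be the set of real $C^1$ functions with $|\phi(y)|+|\nabla\phi(y)|\le(1+|y|)^{-d-1}$. Put $\phi_t=t^{-d}\phi(\cdot/t)$ and $\mathcal Gf=(\phi_t*f)_{\phi\in\mathcal A,\,t>0}$. We claim that
$$\|\mathcal Gf\|_{\Lambda_1}\lesssim\|f\|_{H_1(\mathbb R^d)}.\tag{8.3}$$
Since a multiple of $P_1$ lies in $\mathcal A$, this contains one half of Theorem D.

By (P1), it suffices to treat a finite sum $f=\sum\lambda_ia_i$ of column atoms $a_i=b_ih_i$, with $\lambda_i>0$ and $\sum\lambda_i=1$. Let $B_i=B(c_i,r_i)$ be their balls.

The *near part* of $\phi_t*f$ is $\sum_i\lambda_i1_{2B_i}\,\phi_t*a_i$. It is the $(1,1)$ entry of $(\phi_t*A)C$, where
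$$A=\sum_i(\lambda_i|B_i|)^{1/2}b_i\otimes e_{1i},\qquad C=\sum_i(\lambda_i/|B_i|)^{1/2}1_{2B_i}h_i\otimes e_{i1}.$$
Both $A$ and $C$ have $L_2$-norm $\lesssim1$. We have $\pm\phi_t*\operatorname{Re}A\lesssim P_t*|\operatorname{Re}A|$, and likewise for the imaginary part. The Poisson maximal inequality and (2.1) therefore bound the near part.

For the *far part*, the cancellation of $a_i$ gives, for $y\notin2B_i$,
$$\pm\operatorname{Re}(\phi_t*a_i)(y)\lesssim\frac{r_i}{|y-c_i|^{d+1}}\int|\operatorname{Re}a_i| .$$
The right side does not depend on $\phi$ or $t$, and its $L_1$-norm over the complement of $2B_i$ is $\lesssim1$. Sum over $i$ with weights $\lambda_i$, do the same for imaginary parts, and use (P3). This proves (8.3).

### Step 2: a random walk

We transfer to martingales, following the idea of Burkholder, Gundy and Silverstein [BGS].

Fix $T>0$. Let $Z_1=(Y_1,T)$, where $Y_1$ is distributed according to Lebesgue measure. Given $Z_n=(Y_n,t_n)$, let $Z_{n+1}$ be uniform on the sphere with centre $Z_n$ and radius $t_n/2$. Let $\Omega$ be the underlying $\sigma$-finite space and $(\mathcal F_n)$ the natural filtration. Put $Z_0=Z_1$ and $\mathcal F_0=\mathcal F_1$.

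The walk is Brownian motion sampled at exit times, so $Z_n$ converges to a boundary point $(W,0)$. The conditional density of $W$ given $\mathcal F_n$ is $P_{Z_n}$. The law of $W$ is Lebesgue measure.

Let $\mathcal P$ be the conditional expectation given $W$, which is a contraction on $L_1$. If $X\in L_1(\Omega;L_1(\mathcal M))$ is $\mathcal F_n$-measurable, then $\mathcal PX(y)=\int_\Omega X\,P_{Z_n}(y)$.

We claim that for martingales relative to $L_\infty(\mathcal F_n)\bar\otimes\mathcal M$ with $X_1=0$,
$$\|\mathcal PX_\infty\|_{H_1(\mathbb R^d)}\lesssim\|X\|_{H_1}.\tag{8.4}$$
By (T3) and density, it suffices to bound the left side by the $h_1^d$-norm and by the $h_1^c$-norm, for simple $X$ with $X_1=0$.

For the $h_1^d$-norm, write
$$\mathcal P(dX_n)=\int_\Omega dX_n\,(P_{Z_n}-P_{Z_{n-1}}).$$
By Harnack's inequality and (8.1), $\|P_{Z_n}-P_{Z_{n-1}}\|_{\mathsf H^1}\lesssim1$. Then (8.2) bounds this term by a multiple of $\|dX_n\|_1$.

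For the $h_1^c$-norm, write $X_N=\sum_lA_lC_l$ as in Lemma 6.1 with $p=1$. Then
$$\mathcal P(A_lC_l)=\int_\Omega g_lC_l,\qquad g_l(y)=\mathbb E\big[A_lP_{Z_N}(y)\mid\mathcal F_{l-1}\big].$$
We have $\int g_l(y)\,dy=\mathbb E[A_l\mid\mathcal F_{l-1}]=0$. Also $\mathbb E[P_{Z_N}(y)\mid\mathcal F_{l-1}]=P_{Z_{l-1}}(y)$. Conditional Cauchy–Schwarz therefore gives
$$\int\frac{\|g_l(y)\|^2_{L_2(\mathcal M)}}{P_{Z_{l-1}}(y)}\,dy\le\mathbb E\big[\|A_l\|^2_{L_2(\mathcal M)}\mid\mathcal F_{l-1}\big].$$
By (8.1) and (8.2),
$$\|\mathcal PX_N\|_{H_1(\mathbb R^d)}\lesssim\sum_l\|A_l\|_2\|C_l\|_2\lesssim\|s_c(X)\|_1 .$$
This proves (8.4).

### Step 3: the maximal function along the walk

Let $f\in H_1(\mathbb R^d)$ be self-adjoint. Put
$$u(y,t)=P_t*f(y),\qquad X_n=u(Z_n),\qquad Uf=(P_t*f)_{t>0}.$$
Then $X_n=\mathbb E[f(W)\mid\mathcal F_n]$. We claim that for $0<\delta<1$,
$$\|X\|_{\Lambda_1}\le C\delta\,\|\mathcal Gf\|_{\Lambda_1}+C_\delta\|Uf\|_{\Lambda_1},\tag{8.5}$$
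with constants independent of $T$.

Let $(v_k)$ be dense in the unit ball of $\mathbb R^d$, and put
$$X_{n,k}=u(Y_n+\delta t_nv_k,t_n)-u(Y_n,t_n).$$
Fix $\lambda>0$. To *treat* an operator $a$ at level $\nu$ means to replace the current projection $q$ by $q-\chi_\nu(qaq)$. Start with $q=1$. At each time $n=1,2,\dots$, do the following.

1. Treat $X_{n,1},X_{n,2},\dots$ successively at level $\lambda/4$. Call the removed projections $p_{n,k}$, and let $q_n$ be the limiting projection.
2. Treat $X_n$ at level $\lambda$, removing $p_n=\chi_\lambda(q_nX_nq_n)$.

The projections produced at time $n$ are $\mathcal F_n$-measurable, and
$$m_X(\lambda)\le\sum_{n,k}\tau(p_{n,k})+\sum_n\tau(p_n).\tag{8.6}$$

For $\eta>0$ let $\Omega_n^\eta=\{|W-Y_n|<\eta t_n\}$. Its conditional probability given $\mathcal F_n$ is a constant $c_\eta>0$. Hence $\tau(1_{\Omega_n^\eta}p)=c_\eta\tau(p)$ for every $\mathcal F_n$-measurable projection $p$.

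We need one observation. Suppose a projection $e$ with $\tau(1-e)<\infty$ satisfies $\|e(\phi_t*f)e\|_\infty\le s$ for all $\phi\in\mathcal A$ and $t>0$. By separability of $C_0(\mathbb R^d)$, these inequalities hold pointwise outside a single null set. The projection $e(W)$ therefore bounds $(\phi_t*f)(W)$ by $s$ even when $\phi$ and $t$ are random. Moreover $\tau(1-e(W))=\tau(1-e)$. The same applies to the family $Uf$.

*The first sum in (8.6).* On $\Omega_n^1$ we have $X_{n,k}=C\delta\,(\phi_{t_n}*f)(W)$ for a random $\phi\in\mathcal A$. Apply Theorem 3.1 at level $\lambda/4$ to any finite subfamily of $(1_{\Omega_n^1}X_{n,k})$, with the projections that were current when these operators were treated. The indicators are central, so the projections counted by the theorem are $1_{\Omega_n^1}p_{n,k}$. By the observation,
$$c_1\sum_{n,k}\tau(p_{n,k})\le30\,\Gamma_{\mathcal Gf}\big(\lambda/(4C\delta)\big).$$

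*The second sum.* Put $x_n=1_{\Omega_n^\delta}X_n$ and $y_n=1_{\Omega_n^\delta}u(W,t_n)$. We have $\|q_nX_{n,k}q_n\|_\infty\le\lambda/4$ for all $k$. Since $(v_k)$ is dense, it follows that $\|q_n(x_n-y_n)q_n\|_\infty\le\lambda/4$. Theorem 3.1 and the observation give
$$c_\delta\sum_n\tau(p_n)\le30\,\Gamma_{Uf}(\lambda).$$
In both applications the operators lie in $L_1$, by Harnack's inequality.

Integrating (8.6) in $\lambda$ and using (3.1) proves (8.5).

### Step 4: conclusion

We have $\mathcal P(X_\infty-X_1)=f-P_{2T}*f$. Combine (8.4), Theorem A, (8.5) and (8.3). For self-adjoint $f\in H_1(\mathbb R^d)$ this gives
$$\|f-P_{2T}*f\|_{H_1(\mathbb R^d)}\le C\delta\|f\|_{H_1(\mathbb R^d)}+C_\delta\|Uf\|_{\Lambda_1}.\tag{8.7}$$

Now let $f\in L_1$ with $L:=\|Uf\|_{\Lambda_1}<\infty$. By (P2) we may assume $f$ is self-adjoint. Put $k_\epsilon=P_\epsilon-P_{1/\epsilon}\in\mathsf H^1$ and $f_\epsilon=k_\epsilon*f$. Then $\|Uf_\epsilon\|_{\Lambda_1}\le2L$.

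By (8.2), $\|k*f\|_{H_1(\mathbb R^d)}\lesssim\|k\|_{\mathsf H^1}\|f\|_1$ for scalar $k$. Hence $f_\epsilon\in H_1(\mathbb R^d)$, and $P_{2T}*f_\epsilon\to0$ in this space as $T\to\infty$. Apply (8.7) to $f_\epsilon$, let $T\to\infty$, and choose $\delta$ with $C\delta\le\frac12$. We obtain
$$\sup_\epsilon\|f_\epsilon\|_{H_1(\mathbb R^d)}\lesssim L .$$

It remains to let $\epsilon\to0$. For finitely many disjoint intervals $(s_i,t_i)$ with $0<s_i<t_i<\infty$, we have
$$\sum_i\|(P_{s_i}-P_{t_i})*g\|^2_{H_1(\mathbb R^d)}\lesssim\|g\|^2_{H_1(\mathbb R^d)}.\tag{8.8}$$
Indeed, by the atomic decomposition and (8.2), it suffices to prove this in $\mathsf H^1$. The multipliers $\sum_i\pm(e^{-s_i|\xi|}-e^{-t_i|\xi|})$ satisfy Mikhlin's conditions uniformly, so they are uniformly bounded on $\mathsf H^1$. The space $\mathsf H^1$ has cotype $2$, since the Riesz transforms embed it in a Hilbert-valued $L_1$-space. These two facts give (8.8).

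Apply (8.8) to $g=f_\epsilon$. As $\epsilon\to0$, $(P_s-P_t)*k_\epsilon\to P_s-P_t$ in $\mathsf H^1$. Hence
$$\sum_i\|(P_{s_i}-P_{t_i})*f\|^2_{H_1(\mathbb R^d)}\lesssim L^2$$
for all such systems of intervals. It follows that $(f_\epsilon)$ is Cauchy in $H_1(\mathbb R^d)$ as $\epsilon\to0$. Its limit is $f$, since $f_\epsilon\to f$ locally in $L_1$. Thus $f\in H_1(\mathbb R^d)$ and $\|f\|_{H_1(\mathbb R^d)}\lesssim L$. ∎
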